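\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The rate of convergence of the free energy for spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free energy of every spherical mixed $p$-spin model
converges at rate $N^{-2/3}$, up to a factor $(\log N)^{2/3}$. The logarithm
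is absent whenever the Parisi measure has an atom at the bottom of its
support, for instance whenever there is an external field or a $3$-spin term,
or no $2$-spin term. The rate $N^{-2/3}$ is attained by the $2$-spin model, so
the exponent is optimal. Odd interactions, critical temperatures and full
replica symmetry breaking are all allowed, and the proof does not use the
Parisi formula.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the speed at which the free energy of a spherical mixed
$p$-spin model approaches its limit. The limit is given by the
Crisanti--Sommers form \cite{CS} of the Parisi formula, proved by Talagrand
\cite{Tal} and W.-K. Chen \cite{ChenASS}. Subag \cite{SubConv} showed that the
limit exists without using the formula, by adapting the Guerra--Toninelli
interpolation \cite{GT}, and Huang and Sellke \cite{HS} gave a geometric proof
of the lower bound. Recently the limit was identified for non-convex
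multi-species and vector spherical models as well \cite{CM,ChenVec}.

Much less is known about the error at finite $N$. On the sphere it has been
determined in special cases, such as the $2$-spin model \cite{BL} and the pure
models at very low temperature \cite{SubGibbs}, but we know of no earlier rate
for a general mixture. For discrete spins, Aronow and Lopatto \cite{AL} proved
the bound $O(N^{-1/2})$ for the Sherrington--Kirkpatrick model without external
field, and improved it to $O(N^{-2/3})$ at low temperature using the structure
of its Parisi measure. Building on their method, Ho \cite{Ho} obtained
$O(N^{-1/4})$ for general vector spins with finitely many values. We find the
optimal exponent for the class of all spherical mixtures.

Let $\xi(t)=\sum_{p\geq1}\gamma_p^2t^p$ have radius of convergence larger than
$1$. The Hamiltonian with \emph{mixture} $\xi$ is
\[
H_N(\bs)=\sum_{p\ge1}\gamma_pN^{-\frac{p-1}{2}}\sum_{i_1,\dots,i_p=1}^N
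J_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},
\]
with independent standard normal coefficients, so that its covariance is
$N\xi(\bs\cdot\bs'/N)$. With $\mu_N$ the uniform probability measure on the
sphere of radius $\sqrt N$ in $\R^N$, put
\[
Z_N=\int e^{H_N}d\mu_N,\qquad F_N=F_N(\xi)=\frac1N\E\log Z_N.
\]
For a probability measure $\nu$ with compact support in $[0,1)$, let
$\phi(s)=\int_s^1\nu([0,r])\,dr$ and
\[
S(\nu)=\frac12\int_0^1\Big(\frac1{\phi(s)}-\frac1{1-s}\Big)ds,\qquad
\cC(\nu)=S(\nu)+\frac12\Big(\xi(1)-\int\xi\,d\nu\Big).
\]
The Crisanti--Sommers functional $\cC$ is strictly convex and attains its
minimum $P=P(\xi)$, see \cite{Tal}. From now on $\nu$ is the minimizer, called
the Parisi measure. We say that $\xi$ is \emph{regular} if $\nu$ has an atom at
$q_0:=\min\supp\nu$. Set $\ell_N=1$ if $\xi$ is regular and
$\ell_N=(\log N)^{2/3}$ otherwise.

\begin{thm}\label{thm}
For every mixture $\xi$ there is $C=C(\xi)$ such that, for all $N\ge2$,
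\[
P-C\ell_NN^{-2/3}\le F_N\le P+CN^{-2/3}.
\]
If $\xi(t)=\gamma^2t^2$ with $\gamma^2>1/2$, then
$\limsup_N N^{2/3}(F_N-P)<0$.
\end{thm}

We have not been able to remove the logarithm for mixtures that are not
regular. The next lemma shows that they are quite special.

\begin{lem}\label{lem:structure}
If $\xi$ is not regular, then $\gamma_1=\gamma_3=0<\gamma_2$,
$\xi'''\not\equiv0$, and $\supp\nu$ contains an interval $[0,q]$ with $q>0$.
\end{lem}

We use the Parisi measure through its first order condition. Define $\eta$ and
$G$ on $[0,1)$ by
\[
\eta(0)=\eta'(0)=0,\qquad\eta''=\phi^{-2},\qquad G=\eta-\xi.
\]
The derivative of $\cC$ at $\nu$ in the direction $\nu'-\nu$ is
$\frac12\int G\,d(\nu'-\nu)$. Hence the minimizer is characterized by
\begin{equation}\label{eq:opt}
G(s)=\min G\quad\text{for all }s\in\supp\nu.
\end{equation}

The proof of Theorem \ref{thm} has three steps. The first two concern the
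fractional moments
\[
L_N(\lambda)=\frac1{N\lambda}\log\E Z_N^\lambda,\qquad L_N(0)=F_N.
\]

\begin{prop}\label{prop:upper}
For $\lambda=\nu(\{0\})$ we have $L_N(\lambda)\le P+CN^{-2/3}$.
\end{prop}

When $\xi$ is convex on $[-1,1]$ this follows from Guerra's bound \cite{Guerra}.
Odd interactions are usually treated by Talagrand's positivity principle, as in
\cite{SubConv}, at the price of a perturbation that is too large for our
purpose. We instead perturb the order parameter, which has a cost of second
order, and prove that the overlap concentrates around a nonnegative
conditional mean. The use of a hierarchical field to regularize overlaps goes
back to Mourrat \cite{Mourrat}.

\begin{prop}\label{prop:lower}
If $0\in\supp\nu$ and $\lambda\in(0,1)$, then
$L_N(\lambda)\ge P-C(\xi,\lambda)N^{-2/3}$.
\end{prop}

The method for this step is that of Aronow and Lopatto \cite{AL}: one optimizes
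the order parameter at finite $N$ and applies the Brascamp--Lieb inequality
conditionally on the spin. To cover all mixtures we run it with $\eta$ in
place of $\xi$. The constant blows up as $\lambda\to0$, so the two propositions
control $F_N$ only when $\nu$ has an atom at $0$. The third step reduces every
model to that case.

Let $q=q_0$ if $\xi$ is regular, and otherwise take $q$ from Lemma
\ref{lem:structure}. Define
\[
\xi_s(t)=\xi(s+t)-\xi(s)-\xi'(s)t,\qquad\zeta(t)=\xi_q((1-q)t).
\]

\begin{prop}\label{prop:reduce}
If $q>0$, then for large $N$ there is $n$ with $0\le N-n\le CN^{1/3}$ such that
\[
NF_N(\xi)\ge nF_n(\zeta)+N\int_0^q\frac{ds}{\phi(s)}+\frac N2\log(1-q)
-C\ell_NN^{1/3}.
\]
\end{prop}

Splitting a model at a point of $\supp\nu$ is the strategy of \cite{HS}. To
reach the radius $\sqrt{Nq}$ with the required precision we use, for regular
mixtures, an iteration in the spirit of Bolthausen \cite{Bolt}. For the others
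we use a second order variant of Subag's Hessian descent \cite{SubFollow},
which we analyze by majorization of spectra.

\begin{proof}[Proof of Theorem \ref{thm}]
The upper bound follows from Proposition \ref{prop:upper} and Jensen's
inequality. For the lower bound we use, as in \cite{AL}, a theorem of
W.-K. Chen \cite{ChenConv}: if $X$ is a convex Lipschitz function of a
standard Gaussian vector, then $\lambda\mapsto\lambda^{-1}\log\E e^{\lambda X}$
is convex. Truncating the mixture and passing to the limit, we see that $L_N$
is convex. If $\lambda=\nu(\{0\})>0$, Propositions \ref{prop:upper} and
\ref{prop:lower} give
\begin{equation}\label{eq:atom}
F_N\ge2L_N(\lambda/2)-L_N(\lambda)\ge P-CN^{-2/3}.
\end{equation}

Otherwise $q>0$ and $G'(q)=0$. Consider the image of $\nu$ under
$s\mapsto(s-q)_+/(1-q)$. The function $G$ associated with this measure and with
$\zeta$ is $t\mapsto G(q+(1-q)t)-G(q)$. By \eqref{eq:opt}, the image is the
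Parisi measure of $\zeta$. It gives mass $\nu([0,q])>0$ to the origin, so
\eqref{eq:atom} applies to $\zeta$. A change of variables gives
\[
P(\xi)-P(\zeta)=\frac12\Big(\xi'(q)\phi(q)-\int_0^q\xi'\phi'
+\int_0^q\frac1\phi+\log(1-q)\Big)=\int_0^q\frac1\phi+\frac12\log(1-q).
\]
For the second equality we integrated by parts, using that $\xi'(q)=\eta'(q)$
and $\xi'\phi'=\eta'\phi'$ a.e.\ on $[0,q]$. The lower bound now follows from
Proposition \ref{prop:reduce}.

Finally, let $\xi(t)=\gamma^2t^2$ with $\gamma^2>1/2$. Then $\nu=\delta_q$ with
$1-q=(2\gamma^2)^{-1/2}$, and $G(0)=G(q)$. Hence
$\cC(\lambda\delta_0+(1-\lambda)\delta_q)\le P+C\lambda^2$. Guerra's bound,
which is \eqref{eq:convex} below, with $\lambda=N^{-1/3}$ shows that
$X_N=N^{-1/3}(\log Z_N-NP)$ satisfies $\sup_N\E e^{X_N}<\infty$. Baik and Lee
\cite{BL} proved that $X_N$ converges in law to a positive multiple of the GOE
Tracy--Widom variable, whose mean is negative. Since $(X_N)_+$ is uniformly
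integrable, Fatou's lemma gives $\limsup\E X_N<0$.
\end{proof}

Section \ref{sec:interp} sets up the interpolation. Propositions
\ref{prop:upper} and \ref{prop:lower} are proved in Sections \ref{sec:upper}
and \ref{sec:lower}, and Lemma \ref{lem:structure} and Proposition
\ref{prop:reduce} in Section \ref{sec:reduce}. Throughout, $N$ is large, and
$c,C>0$ may depend on $\xi$ but not on $N$.

\section{The interpolation}\label{sec:interp}

Fix $t\in[0,1]$, $\lambda\in[0,1)$ and a nondecreasing function
$Q:[\lambda,1]\to[0,T]$. Put
$m(\tau)=\lambda+|\{u\in[\lambda,1]:Q(u)\le\tau\}|$. Let $\Phi$ solve the Parisi
equation on $[0,T]\times\R^N$,
\[
\partial_\tau\Phi+\tfrac12\big(\Delta\Phi+m|\nabla\Phi|^2\big)=0,\qquad
\Phi(T,x)=\log\int e^{\sqrt tH_N(\bs)+x\cdot\bs}d\mu_N(\bs)-\frac{NT}2,
\]
and set $f(t,Q)=(N\lambda)^{-1}\log\E e^{\lambda\Phi(0,0)}$, read as
$\E\Phi(0,0)/N$ if $\lambda=0$. This does not depend on $T$, and
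$f(1,0)=L_N(\lambda)$. The function $\Phi$ is jointly convex in $x$ and the
disorder $J$, and its spatial derivatives are bounded.

Tilt the law of $J$ by $e^{\lambda\Phi(0,0)}$. Given $J$, let
$dX_\tau=m(\tau)\nabla\Phi(\tau,X_\tau)d\tau+dB_\tau$ with $X_0=0$ and $B$ a
Brownian motion. Then sample $\bs$ with density proportional to
$e^{\sqrt tH_N(\bs)+X_T\cdot\bs}$. We write $\bP$ and $\bE$ for this law, and
$\cF_\tau$ for the $\sigma$-field generated by $J$ and $(X_s)_{s\le\tau}$. Let
\[
M_\tau=\nabla\Phi(\tau,X_\tau),\quad A_\tau=\nabla^2\Phi(\tau,X_\tau),\quad
\Sigma_\tau=\operatorname{Cov}(\bs\,|\,\cF_\tau),\quad
r_\tau=\frac{|M_\tau|^2}N,\quad\rho(\tau)=\bE r_\tau.
\]
Let $R_\tau=\bs\cdot\bs'/N$, where $(X',\bs')$ is a conditionally independent
copy of $(X,\bs)$ given $\cF_\tau$. A subscript $u$ or $v$ stands for the time
$Q(u)$ or $Q(v)$; for example $\Phi_u=\Phi(Q(u),X_{Q(u)})$.

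We recall some standard facts, see \cite{Guerra,TalLD,AC} and, for the
$N$-dimensional formulation, \cite{AL,Ho}. By It\^o's formula,
$M_\tau=\bE[\bs|\cF_\tau]$, $dM=A\,dB$, and $A_\tau+\int_0^\tau mA^2$ is a
martingale. As $A_T=\Sigma_T$, we get
$A_\tau=\bE[A_T+\int_\tau^TmA^2|\cF_\tau]$ and
$\Sigma_\tau=\bE[A_T+\int_\tau^TA^2|\cF_\tau]$. Therefore
\begin{equation}\label{eq:basic}
m(\tau)\Sigma_\tau\preceq A_\tau,\qquad N\rho'(\tau)=\bE\tr A_\tau^2.
\end{equation}
Moreover $\bE[R_\tau|\cF_\tau]=r_\tau$ and
\begin{equation}\label{eq:condvar}
N^2\bE(R_\tau-r_\tau)^2=\bE\big[\tr\Sigma_\tau^2+2M_\tau^T\Sigma_\tau M_\tau\big].
\end{equation}
By Girsanov's theorem, given $J$, the density of $(X_s)_{s\le\tau}$ with respect
to Wiener measure is
\begin{equation}\label{eq:density}
\exp\Big(m(\tau)\Phi(\tau,X_\tau)-\int_\lambda^{m(\tau)}\Phi_v\,dv
-\lambda\Phi(0,0)\Big).
\end{equation}
Lastly, Gaussian integration by parts and linearization of the equation give
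the derivative in $t$ and the first variation in $m$ or $Q$:
\begin{equation}\label{eq:deriv}
\partial_tf=\frac12\Big(\xi(1)-\int_\lambda^1\bE\xi(R_u)du\Big),\qquad
\delta f=\frac12\int_0^T\rho\,\delta m\,d\tau
=-\frac12\int_\lambda^1\bE R_u\,\delta Q(u)\,du.
\end{equation}

The next lemma restricts a partition function to a slice of the sphere. For a
function $H$ on a subspace $V\subset\R^N$, let $\Lambda(H,V,s)$ be the logarithm
of the average of $e^H$ over $\{v\in V:|v|^2=Ns\}$.

\begin{lem}\label{lem:slice}
Let $U\subset V$ have dimensions $k\le\sqrt N$ and $d\ge N/2$. Let $x\in U$
satisfy $|x|^2=N(s-s')$, where $c\le s'\le s\le1$. If $|\nabla H|\le K\sqrt N$
and $\|\nabla^2H\|\le K$ on the ball of radius $\sqrt{Ns}$, then
\[
\Lambda(H,V,s)\ge\Lambda(H(x+\cdot),V\cap U^\perp,s')+\frac N2\log\frac{s'}s
-C(1+K)(k+\log N).
\]
\end{lem}

\begin{proof}
The symmetric set $\mathcal B=\{y\in U:|y|^2\le k,\ |x\cdot y|\le1\}$ has volume
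at least $e^{-Ck}N^{-1/2}$. The projection onto $U$ of a uniform point has
density $c_{d,k}(1-|z|^2/Ns)^{(d-k-2)/2}$ with $c_{d,k}\ge e^{-Ck}$. On
$x+\mathcal B$ this is at least $e^{-Ck}(s'/s)^{N/2}$. For $v\in V\cap U^\perp$
with $|v|^2=Ns'$ and $y\in\mathcal B$, let $\bs_y=x+y+\theta_yv$, where
$\theta_y=1+O(k/N)$ is chosen so that $|\bs_y|^2=Ns$. Then
$|\bs_y-\bs_{-y}|^2\le Ck$, and the midpoint of $\bs_y$ and $\bs_{-y}$ is within
$Ck/\sqrt N$ of $x+v$. So $H(\bs_y)+H(\bs_{-y})\ge2H(x+v)-CKk$. Use the
convexity of the exponential and integrate over $y$ and $v$.
\end{proof}

For $H_N$ the hypothesis holds with a random $K$ such that $\E K\le C$, see
\cite[Section 2.1]{SubConv}.

We now estimate $f(0,Q)$. Part (1) below is a finite-$N$ form of the relation
between the Hopf and Crisanti--Sommers formulas, cf.\ \cite{CM,Convex}. Let
$\eta^*(\tau)=\sup_{0\le s<1}(s\tau-\eta(s))$.

\begin{lem}\label{lem:linear}
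The following hold with constants that may also depend on $T$.
\begin{enumerate}
\item If $\nu'$ has quantile function $\pi$, $\nu'(\{0\})\ge\lambda$ and
$\supp\nu'\subset[0,1-c]$, then
\[
f(0,Q)\le S(\nu')-\frac12\int_\lambda^1Q(u)\pi(u)\,du+C\frac{\log N}N.
\]
\item We have
\[
f(0,Q)+\frac12\int_\lambda^1\eta^*(Q(u))\,du\ge
S(\nu)-\frac12\int\eta\,d\nu-C\frac{\log N}N.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $\lambda>0$. Indeed $f$ increases with $m$, so the case
$\lambda=0$ follows by replacing $m$ with $m\vee\lambda$, setting $\pi=0$ on
$[0,\lambda)$ and letting $\lambda\downarrow0$. In this part $\phi$ is
associated with $\nu'$. Put $a_0=1/\phi(0)$, $a(\tau)=a_0+\int_0^\tau m$ and
$b=a(T)$.

The spherical average of $e^{x\cdot\bs}$ increases with the radius. Restricting
the Gaussian measure of variance $1/b$ to $N\le|\bs|^2\le N+1$, we therefore get
\[
\log\int e^{x\cdot\bs}d\mu_N\le\frac{|x|^2}{2b}+\frac N2(b-1-\log b)+C\log N.
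\]
The function $|x|^2/2a(\tau)+\frac N2\int_\tau^T1/a$ solves the Parisi equation.
Since $\int_0^Tm/a=\log(b/a_0)$,
\[
2f(0,Q)\le\int_0^T\frac{1-m}a\,d\tau+b-1-\log a_0-T+C\frac{\log N}N.
\]
Let $\chi(u)=\phi(\pi(u))=1-u\pi(u)-\int_u^1\pi$ and $a_u=a(Q(u))$. By Fubini's
theorem and $\log x\le x-1$,
\[
\int_0^T\frac{1-m}a\,d\tau=\int_\lambda^1\log\frac{a_u}{a_0}\,\frac{du}{u^2}
\le\int_\lambda^1\big[(a_u-a_0)\chi+(a_0\chi-1)-\log(a_0\chi)\big]\frac{du}{u^2}.
\]
Note that $v\int_v^1\chi(u)u^{-2}du=1-v-\int_v^1\pi$. Hence the first term on the
right contributes $T-(b-a_0)-\int Q\pi$ and the second contributes $1-a_0$. By
Fubini's theorem the third contributes
$\int_0^1\nu'((s,1))\phi(s)^{-1}ds=2S(\nu')+\log a_0$. This proves (1).

(2) Let $s(\tau)$ be the inverse of $\eta'$, and enlarge $T$ so that
$s(T)\ge\max\supp\nu$. Start a martingale $\alpha$ at a unit vector and let
$d\alpha=\sqrt{N/(N-1)}\,\phi(s(\tau))\Pi_\alpha dB$, where $\Pi_\alpha$ projects
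onto $\alpha^\perp$. Then $|\alpha_\tau|^2=1+Ns(\tau)$. By It\^o's formula,
\[
\Phi(0,0)\ge\E\Big[\Phi\Big(T,B_T+\int_0^Tm\alpha\Big)
-\frac12\int_0^Tm|\alpha|^2\Big].
\]
Bound $\Phi(T,\cdot)$ from below by Lemma \ref{lem:slice} at the point
$\alpha_T$ and Jensen's inequality. Up to an error $C\log N/N$, this gives
\[
2f(0,Q)\ge\int_0^T\big(m(\tau)s(\tau)+2\phi(s(\tau))-1\big)d\tau+\log(1-s(T)).
\]
Since $(\eta^*)'=s$, we have $\int_0^T(1-m)s\,d\tau=\int_\lambda^1\eta^*(Q(u))du$.
Adding this term to the right-hand side yields
\[
\int_0^{s(T)}\frac{s-1+2\phi(s)}{\phi(s)^2}ds+\log(1-s(T))
=2S(\nu)-\int\eta\,d\nu,
\]
because $\int\eta\,d\nu=\int_0^1(1-s-\phi)\phi^{-2}ds$.
\end{proof}

\section{Proof of Proposition \ref{prop:upper}}\label{sec:upper}

Let $D(r,s)=\xi(r)-\xi(s)-\xi'(s)(r-s)$, and let $\nu'$ and $\pi$ be as in Lemma
\ref{lem:linear}(1). Given nondecreasing functions $q_t:[\lambda,1]\to[0,1]$,
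put $Q_t(u)=\int_t^1\xi'(q_s(u))ds$. Differentiate $f(t,Q_t)$ by
\eqref{eq:deriv} and apply Lemma \ref{lem:linear}(1) at $t=0$. The result is
\begin{equation}\label{eq:sumrule}
L_N(\lambda)\le\cC(\nu')+\frac12\int_0^1\!\!\int_\lambda^1
\big[D(\pi(u),q_t(u))-\bE D(R_u,q_t(u))\big]du\,dt+C\frac{\log N}N,
\end{equation}
where $\bE$ refers to $(t,Q_t)$. If $\xi$ is convex on $[-1,1]$, the choice
$q_t=\pi$ gives
\begin{equation}\label{eq:convex}
L_N(\lambda)\le\cC(\nu')+C\log N/N.
\end{equation}

Now take $\nu'=\nu$ and $\lambda=\nu(\{0\})$. We may assume that $\xi$ is not
linear. We may also assume $\lambda<1$, since otherwise
$L_N(1)=\xi(1)/2=P$. Take $\pi$ right-continuous and let $q_*=\pi(\lambda)$.
Then $\xi''(q_*)>0$. This is clear if $q_*>0$. If $q_*=0$, zeros of $G'$
accumulate at $0$, so $\xi''(0)=\phi(0)^{-2}$.

Fix $b>0$ such that
\begin{equation}\label{eq:b}
D(r,s)\ge0\quad\text{for }s\in[q_*,q_*+b],\ r\in[-q_*-3b,1].
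\end{equation}
If $q_*=0$, this is possible because $\xi''(0)>0$. If $q_*>0$, it is possible by
continuity, because $D\ge0$ on $[0,1]^2$ and, monomial by monomial,
$D(r,q_*)>0$ for $r\in[-q_*,0]$. We use
\[
q_t(u)=\pi(u)+\delta_t(u-\lambda),\qquad
\delta_t=\min\{\bar\delta,\,N^{-1/3}(1-t)^{-1/4}\}.
\]
The constants $\bar\delta>0$ and $w>0$ are chosen so small that $q_t\le1$
everywhere and $q_t\le q_*+b$ on $[\lambda,\lambda+2w]\subset[\lambda,1]$. Then
$dQ_t\ge\kappa\,du$, with $\kappa=\xi''(q_*)(1-t)\delta_t$. The following
estimates are proved below.

\begin{lem}\label{lem:thermal}
Suppose that $dQ\ge\kappa\,du$.
\begin{enumerate}
\item For $w_0>0$, we have
$\int_{\lambda+w_0}^1\bE(R_u-r_u)^2du\le20/(w_0^3N\kappa)$.
\item Let $u\le\lambda+w/2$ and $v\ge\lambda+w$, and let $M'$ belong to the copy
that defines $R_u$. Then $\bE(R_u-M_v\cdot M'_v/N)^2\le C/(w^3N\kappa)$.
\end{enumerate}
\end{lem}

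Fix $t<1$ and $w_0\le w/2$. For $u\ge\lambda+w_0$, Taylor's formula around
$r_u$ gives
\[
\bE D(R_u,q_t(u))\ge\bE D(r_u,q_t(u))-\xi''(1)\bE(R_u-r_u)^2,
\]
and $D(r_u,q_t(u))\ge0$ since $r_u\ge0$. We will use this nonnegative term to
pay for the levels $u<\lambda+w_0$, where no concentration is available.

Take such a $u$, and $v\in[\lambda+w,\lambda+2w]$. By \eqref{eq:b},
$D(R_u,q_t(u))$ can be negative only if $R_u<-q_*-3b$. In that case either one
of $|M_v|^2/N$ and $|M'_v|^2/N$ exceeds $q_*+2b$, or
$|R_u-M_v\cdot M_v'/N|>b$. If $r_v>q_*+2b$, then
$D(r_v,q_t(v))\ge\xi''(q_*)b^2/2$. By Lemma \ref{lem:thermal}(2),
\[
\bE D(R_u,q_t(u))\ge-C\,\bE D(r_v,q_t(v))-\frac C{N\kappa},
\]
with $C$ independent of $w_0$. Average over $v$, integrate over $u$, and fix
$w_0$ with $Cw_0\le w$. Together with Lemma \ref{lem:thermal}(1) and the
boundedness of $D$, this gives
\[
\int_\lambda^1\bE D(R_u,q_t(u))\,du\ge-C\min\{1,(N\kappa)^{-1}\}.
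\]
For $1-t\ge1/N$ we have $(N\kappa)^{-1}\le CN^{-2/3}(1-t)^{-3/4}$. Also,
$D(\pi,q_t)\le C\delta_t^2\le CN^{-2/3}(1-t)^{-1/2}$. Both bounds are integrable
in $t$, so \eqref{eq:sumrule} proves the proposition.\qed

\subsection{Proof of Lemma \ref{lem:thermal}}

Since $Q$ is strictly increasing, $m(Q(u))=u$. Set $y(u)=\bE\,\bs^TA_u\bs$ and
$z(u)=\bE\tr A_u^2$. By \eqref{eq:basic} and \eqref{eq:condvar},
\begin{equation}\label{eq:yz}
\int_\lambda^1z\le\frac N\kappa,\qquad
N^2\bE(R_u-r_u)^2\le\frac{2y(u)}u,\qquad
y(u)\le\bE M_u^TA_uM_u+\frac{z(u)}u.
\end{equation}

Fix $u$, and let $u'=u-(u-\lambda)/4$ and $l=Q(u)-Q(u')\ge\kappa(u-\lambda)/4$.
On $[0,Q(u)]$ write $X_\tau=\tilde X_\tau+h(\tau)Y$, where $Y=X_u-X_{u'}$ and
$h(\tau)=(\tau-Q(u'))_+/l$. Under Wiener measure, $Y$ is independent of
$\tilde X$. By \eqref{eq:density}, the law of $Y$ given $J$ and $\tilde X$ has a
density $e^{-U}$ on $\R^N$ with
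\[
\nabla^2U=\frac Il-uA_u+\int_{u'}^uh(Q(v))^2A_v\,dv.
\]
For a vector field $V$, two integrations by parts give Bochner's identity
\[
\int(\operatorname{div}V-V\cdot\nabla U)^2e^{-U}
=\int\big(\tr(\nabla V)^2+V^T\nabla^2U\,V\big)e^{-U}.
\]
Take $V=M_u$, whose derivative in $Y$ is $A_u$. The left-hand side is
nonnegative, and $\bE M_u^TA_vM_u\le y(v)$ for $v\le u$ by Jensen's inequality.
With \eqref{eq:yz} we obtain
\[
(u-\lambda)y(u)\le uy(u)\le2z(u)+\frac{4N}{\kappa(u-\lambda)}+\int_{u'}^uy(v)\,dv.
\]
Multiply by $u-\lambda$ and integrate. The finite quantity
$\mathcal I=\int_\lambda^1(u-\lambda)^2y(u)du$ then satisfies
$\mathcal I\le6N/\kappa+\frac7{18}\mathcal I$. So $\mathcal I\le10N/\kappa$, and
(1) follows from \eqref{eq:yz}.

For (2), fix a unit vector $e$ and let $g(\tau)=\bE[e^TA_\tau e|\cF_u]$ for
$\tau\ge Q(u)$. Then $g'=-m\bE[|A_\tau e|^2|\cF_u]\le-mg^2$. Hence
$g(Q(v))\le(\int_{Q(u)}^{Q(v)}m)^{-1}\le C/(w^2\kappa)$, and by
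\eqref{eq:basic}, $\|\bE[\Sigma_v|\cF_u]\|\le C/(w^3\kappa)$. Now write
\[
\bs\cdot\bs'-M_v\cdot M_v'=(\bs-M_v)\cdot\bs'+M_v\cdot(\bs'-M_v').
\]
By conditional independence, each term has second moment at most
$CN/(w^3\kappa)$.\qed

\section{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

In this section constants may depend on $\lambda$. Since $0\in\supp\nu$,
\eqref{eq:opt} says that $\eta\ge\xi$, with equality on $\supp\nu$. Define
$\psi$ on $[0,1]$ by $\psi(0)=\psi'(0)=0$ and $\psi''=\eta''\wedge K$. As
$\eta(s)\to\infty$ when $s\to1$, for a large constant $K$ we have
$\xi\le\psi\le\eta$ and $\psi''\ge1$. With $\epsilon=1-t$, let
\[
\cP_t(q)=f(t,\epsilon\psi'(q))+\frac\epsilon2\Big(\xi(1)
+\int_\lambda^1\big[q\psi'(q)-\psi(q)\big](u)\,du\Big),\qquad
V(t)=\min_q\cP_t(q).
\]
Here $q$ ranges over nondecreasing functions $[\lambda,1]\to[0,1]$, a compact
subset of $L^1$. Clearly $V(1)=L_N(\lambda)$. From $\psi\le\eta$ we get
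$s\psi'(s)-\psi(s)\ge\eta^*(\psi'(s))$. So Lemma \ref{lem:linear}(2) gives
\begin{equation}\label{eq:V0}
V(0)\ge P-C\log N/N.
\end{equation}

Fix $t<1$ and a minimizer $q$, and put $\delta=1/(N\epsilon)$. Let $\omega$ be
the image of Lebesgue measure under $q$. By \eqref{eq:deriv}, the first
variation of $\cP_t$ with respect to $\omega$ is $\frac\epsilon2\Psi$, where
\[
\Psi(s)=\int_0^s\psi''(r)\big(r-\rho(\epsilon\psi'(r))\big)dr.
\]
Thus $\omega$ is carried by the minimizers of $\Psi$ on $[0,1]$. The point $1$
is not a minimizer, as $\rho<1$. At any minimizer, the function
$s-\rho(\epsilon\psi'(s))$ vanishes and has nonnegative derivative. This is
also true at $s=0$, since $\rho\ge0$. Using \eqref{eq:basic}, we conclude that
for a.e.\ $u$,
\begin{equation}\label{eq:contact}
\bE R_u=q(u),\qquad\bE\tr A_u^2\le\delta N^2.
\end{equation}

\begin{lem}\label{lem:var}
If \eqref{eq:contact} holds, then
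$\int_\lambda^1\bE(R_u-q(u))^2du\le C\delta^{2/3}$.
\end{lem}

The function $V$ is Lipschitz. Where it is differentiable,
$V'(t)=\partial_t\cP_t(q)$. By \eqref{eq:deriv}, \eqref{eq:contact}, the
inequality $\psi\ge\xi$ and the lemma,
\[
V'(t)=\frac12\int_\lambda^1\big[\psi(q(u))-\bE\xi(R_u)\big]du
\ge-C\int_\lambda^1\bE(R_u-q(u))^2du\ge-C(N\epsilon)^{-2/3}.
\]
Integrating in $t$ and using \eqref{eq:V0} proves the proposition.\qed

\subsection{Proof of Lemma \ref{lem:var}}

We follow \cite{AL}, with a maximal function to choose the averaging intervals.
We may assume $\delta\le1$. Let $Y_u=|\bs-M_u|^2/N$. Then $\bE Y_u=1-q(u)$ and
$\Var Y_u=\Var r_u+4N^{-2}\bE M_u^T\Sigma_uM_u$. By \eqref{eq:basic},
\eqref{eq:condvar} and \eqref{eq:contact},
\begin{equation}\label{eq:RY}
\bE(R_u-q(u))^2\le\Var Y_u+C\delta.
\end{equation}

We first show that for any interval $I\subset[\lambda,1]$,
\begin{equation}\label{eq:BL}
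\Var\Big(\int_IY_u\,du\Big)\le C\delta|I|.
\end{equation}
Represent $J$ and the Wiener path linearly by a sequence $g$ of standard
Gaussian coordinates. By \eqref{eq:density}, the law of $g$ given $\bs$ has
density proportional to
$\exp(\sqrt tH_N(\bs)+X_T\cdot\bs-\int_\lambda^1\Phi_u\,du)$ with respect to the
Gaussian measure. The first two terms are linear in $g$. Let $\partial$ be any
directional derivative in $g$. We have
$\partial Y_u=-2(\bs-M_u)\cdot\partial M_u/N$. Since $\Phi$ is jointly convex,
the Cauchy--Schwarz inequality for its Hessian gives
\[
(\partial Y_u)^2\le\frac4{N^2}\,\partial^2\Phi_u\cdot(\bs-M_u)^TA_u(\bs-M_u).
\]
Consequently,
\[
\Big(\partial\int_IY_u\,du\Big)^2\le\Big(\partial^2\int_\lambda^1\Phi_u\,du\Big)\Xi,
\qquad\Xi=\frac4{N^2}\int_I(\bs-M_u)^TA_u(\bs-M_u)\,du.
\]
The Brascamp--Lieb inequality \cite{BrL} states that
$\Var F\le\E\,\nabla F^T(\nabla^2U)^{-1}\nabla F$ under a density $e^{-U}$ with
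$\nabla^2U\succ0$. Apply it to the first $k$ coordinates given the others, and
let $k\to\infty$ using the triviality of the tail $\sigma$-field. This gives
$\Var(\int_IY_u\,du\,|\,\bs)\le\bE[\Xi|\bs]$. By rotational invariance,
$\bE[Y_u|\bs]$ does not depend on $\bs$. Since
$\bE\Xi=4N^{-2}\int_I\bE\tr(A_u\Sigma_u)du\le C\delta|I|$, we obtain
\eqref{eq:BL}.

Next, $Y_u$ is almost decreasing in $u$. For $u<v$ we have
$Y_u-Y_v\ge U_{u,v}:=2(\bs-M_v)\cdot(M_v-M_u)/N$. Also
$\bE|M_v-M_u|^4\le4N^2(q(v)-q(u))$, so
\[
\bE U_{u,v}^2\le\frac4{N^2}\big(\bE\tr\Sigma_v^2\;\bE|M_v-M_u|^4\big)^{1/2}
\le C\sqrt{\delta(q(v)-q(u))}\le C\delta^{2/3}+C(q(v)-q(u))^2.
\]
Compare $Y_u$ from below with its average over $[u,u+w]$, and from above with
its average over $[u-w,u]$. By \eqref{eq:BL},
\[
\Var Y_u\le C\big(\delta/w+\theta([u-w,u+w])^2+\delta^{2/3}\big),
\]
where $\theta$ is the measure $dq$ plus unit masses at $\lambda$ and $1$. These
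two masses make the bound trivially true if $[u-w,u+w]$ leaves $[\lambda,1]$.

Let $\theta^*(u)=\sup_{w>0}\theta([u-w,u+w])/w\ge1$. The choice
$w=\delta^{1/3}\theta^*(u)^{-2/3}$ gives
$\Var Y_u\le C(\delta\theta^*(u))^{2/3}$. By the Hardy--Littlewood inequality
$|\{\theta^*>x\}|\le C/x$, so $\int_\lambda^1(\theta^*)^{2/3}\le C$. With
\eqref{eq:RY}, this proves the lemma.\qed

\section{Proofs of Lemma \ref{lem:structure} and Proposition \ref{prop:reduce}}
\label{sec:reduce}

\subsection{Proof of Lemma \ref{lem:structure}}

The argument compares $\phi$ with $\varphi=(\xi'')^{-1/2}$, as in \cite{JT}. If
$\nu(\{q_0\})=0$, then $\supp\nu$ accumulates at $q_0$ from the right. By
\eqref{eq:opt} and Rolle's theorem, so do the zeros of $G'$ and of $G''$. At the
latter, $\phi=\varphi$. Hence $\xi''(q_0)>0$ and
$\varphi'(q_0)=\phi'(q_0+)=0$, that is, $\xi'''(q_0)=0$. As $\phi$ is strictly
decreasing to the right of $q_0$, we have $\xi'''\not\equiv0$. Therefore $q_0=0$
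and $\gamma_3=0<\gamma_2$. Also $\gamma_1^2=-G'(0)=0$.

It follows that $\varphi$ is strictly concave on some interval $[0,q]$ with
$0<q\in\supp\nu$. Suppose that $(s,s')\subset(0,q)$ is a component of the
complement of $\supp\nu$. Then $s>0$ and $G''\ge0$ at $s$ and $s'$, so
$\phi\le\varphi$ at both points. Since $\phi$ is affine on $[s,s']$, we get
$\phi<\varphi$ and hence $G''>0$ on $(s,s')$. This contradicts
$G'(s)=G'(s')=0$.\qed

\subsection{Proof of Proposition \ref{prop:reduce} for regular mixtures}

We use two elementary facts here and in the next subsection. First, let $H$ be
a centered Gaussian field with covariance $N\beta(v\cdot v'/N)$ and let
$|x|^2=N\delta$. On a subspace orthogonal to $x$, the homogeneous parts of
$v\mapsto H(x+v)$ are independent, and the part of degree $i$ has covariance
\begin{equation}\label{eq:taylor}
N\beta^{(i)}(\delta)(v\cdot v'/N)^i/i!.
\end{equation}
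Second, let $H$ have covariance $N\xi_q(v\cdot v'/N)$ on a space $V$ of
dimension $n\le N$, and let $g$ be an independent centered Gaussian vector. Then
\begin{equation}\label{eq:end}
\E\Lambda(H+\langle g,\cdot\rangle,V,1-q)\ge nF_n(\zeta).
\end{equation}
Indeed, $g$ can be dropped by Jensen's inequality. What remains is the model
$\zeta$ in dimension $n$, with its Hamiltonian multiplied by $\sqrt{N/n}\ge1$.

Let $k=\lceil N^{1/3}\rceil$ and $0=t_0\le\dots\le t_{2k}=q$. Put
$\delta_j=t_j-t_{j-1}$, $a_0=\xi'(0)$ and $a_j=\xi'(t_j)-\xi'(t_{j-1})$. Starting
from $x_0=0$, define orthonormal vectors $e_j$ and points $x_j$ as follows. Let
$g_j$ be the projection of $\nabla H_N(x_j)$ onto
$V_j=\{e_1,\dots,e_j\}^\perp$, and set
\[
e_{j+1}=g_j/|g_j|,\qquad x_{j+1}=x_j+\sqrt{N\delta_{j+1}}\,e_{j+1}.
\]
If $g_j=0$, take for $e_{j+1}$ a unit vector in $V_j$ determined by
$e_1,\dots,e_j$. For $v\in V_j$ write
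$H_N(x_j+v)=H_N(x_j)+g_j\cdot v+H^j(v)$.

Given $e_1,\dots,e_j$, the vector $g_j$ is centered Gaussian with covariance
$a_jI$ on $V_j$, and $H^j$ is an independent centered Gaussian field with
covariance $N\xi_{t_j}(v\cdot v'/N)$. This follows by induction from
\eqref{eq:taylor} applied to $H^j$, because $e_{j+1}$ does not depend on $H^j$
and $g_j\perp V_{j+1}$. Since $\E|g_j|\ge\sqrt{a_j(N-j-1)}$,
\[
\E H_N(x_{2k})\ge(N-2k)\sum_{j=0}^{2k-1}\sqrt{\delta_{j+1}a_j}.
\]
On $[0,q]$ the function $\phi$ is a constant $\phi_0$. By Lemma \ref{lem:slice}
at $x_{2k}$ and \eqref{eq:end} with $n=N-2k$, it is enough to make the last sum
at least $q/\phi_0-Ck^{-2}$.

For $j<k$ let $t_{j+1}=\phi_0^2\xi'(t_j)$. The point $q$ is fixed by this
nondecreasing map, since $G'(q)=0$. So $\varrho:=q-t_k\ge0$. We have
$\delta_{j+1}=\phi_0^2a_j$, so the first $k$ terms sum to $t_k/\phi_0$. For
$1\le i\le k$ let $\delta_{k+i}=\frac{2\varrho}{k+1}\sin^2\frac{\pi i}{k+1}$. As
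$a_{k+i}\ge\xi''(t_k)\delta_{k+i}$, the remaining terms sum to at least
\[
\varrho\sqrt{\xi''(t_k)}\cos\frac\pi{k+1}\ge
\frac\varrho{\phi_0}-C\varrho\,G''(t_k)-Ck^{-2}.
\]
Here we used that $G''=\phi_0^{-2}-\xi''\ge G''(q)\ge0$ on $[0,q]$.

It remains to check that $\varrho\,G''(t_k)\le Ck^{-2}$. If $G''(q)>0$, the map
is a contraction of $[0,q]$ and $\varrho$ is exponentially small. If $G''(q)=0$
and $\xi'''\equiv0$, then $G''(t_k)=0$. If $G''(q)=0$ and $\xi'''\not\equiv0$,
then $t_{j+1}-t_j=-\phi_0^2G'(t_j)\ge c(q-t_j)^2$. This gives $\varrho\le C/k$
and $G''(t_k)\le C\varrho$.\qed

\subsection{Proof of Proposition \ref{prop:reduce} for the remaining mixtures}

Now $1/\phi=\sqrt{\xi''}$ on $[0,q]$. Let $C_0$ be a large constant. Choose an
integer $K$ such that $\alpha=(\xi''(q)-\xi''(0))/K$ satisfies
$C_0\log N\le N\alpha^3\le2C_0\log N$. The error we can afford is $CN\alpha^2$.
Define $0=t_0<\dots<t_K=q$ by $\xi''(t_j)=a_j:=\xi''(0)+j\alpha$, and put
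\[
\delta_j=t_{j+1}-t_j,\qquad b_0=0,\qquad
b_{j+1}^2=\int_{t_j}^{t_{j+1}}(\xi''-a_j)\le\alpha\delta_j.
\]
On $[0,q]$, $\xi'''$ is comparable to a power of $t$. Hence
$\delta_{j-1}\le C\delta_j$ and $\delta_{K-1}\le C\alpha$.

We write $\Gamma$ for a GOE matrix of the appropriate size, always with
off-diagonal variance $1/N$. For a symmetric matrix $W$ of size $N-j$, let
\[
\cV_j(W)=\E\Lambda\big(b_jg\cdot v+\tfrac12v^TWv+H^j(v),\,\R^{N-j},\,1-t_j\big).
\]
Here $g$ is a standard Gaussian vector, and $H^j$ is now an independent field
with mixture $\xi_{t_j}(t)-a_jt^2/2$. Then $NF_N=\E\cV_0(\sqrt{a_0}\,\Gamma)$.
The function $\cV_j$ is convex, increasing, and invariant under orthogonal
conjugation. We also regard it as a function of the spectrum.

These properties allow us to replace random spectra by deterministic ones.
Consider the flow
\begin{equation}\label{eq:flow}
\frac{dw_i}{da}=\frac1N\sum_{l\ne i}\frac1{w_i-w_l},\qquad w_1>w_2>\cdots.
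\end{equation}
The function $U(a,w)=\E\cV_j(\diag w+\sqrt{a'-a}\,\Gamma)$ is convex in $w$. It
solves the backward equation of Dyson Brownian motion, whose drift is
\eqref{eq:flow}. Along the flow, $\frac d{da}U=-\frac1N\sum_i\partial_i^2U\le0$.
Thus, for $a<a'$,
\begin{equation}\label{eq:jensen}
\E\cV_j\big(\diag w(a)+\sqrt{a'-a}\,\Gamma\big)\ge\cV_j(w(a')).
\end{equation}
Let $h(a)$ be the solution of \eqref{eq:flow} with $N$ particles started at the
origin. It consists of the zeros of the Hermite polynomial $\mathrm{He}_N$
multiplied by $\sqrt{a/N}$. Set $w(a_0)=h(a_0)$. To obtain $w(a_{j+1})$ from
$w(a_j)$, delete the largest particle and run the flow for time $\alpha$. The
following lemma is proved below.

\begin{lem}\label{lem:spectrum}
If $C_0$ is large, the following hold for $a=a_j$, $w=w(a_j)$, $h=h(a_j)$ and
all $j\le K$.
\begin{enumerate}
\item We have $|w_i|\le2\sqrt a$, $w_1\ge2\sqrt a-C\alpha^2$, and
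$\sum_{i\le k}(h_i-w_i)\le Ck\alpha^2$ for $k\le N-j$.
\item For $\tau\in[\alpha,1]$, the point $z=\sqrt{a+\tau}+a/\sqrt{a+\tau}$
satisfies $c\tau^2\le z-2\sqrt a\le C\tau^2$ and
\[
\frac1N\sum_i\frac1{z-w_i}\ge\frac1{\sqrt a}-C\tau,\qquad
\frac1N\sum_i\frac1{(z-w_i)^2}\le\frac1\tau.
\]
\end{enumerate}
\end{lem}

Let $W=\diag w(a_j)$, and let $x$ maximize $b_jg\cdot x+\frac12x^TWx$ over
$|x|^2=N\delta_j$. Denote the expected maximum by $\mathcal E_j$. The gradient
$b_jg+Wx$ is parallel to $x$, and $x$ is independent of $H^j$. By
\eqref{eq:taylor}, the expansion of $H^j(x+v)$ on $x^\perp$ consists of a
centered constant, a linear term of strength $b_{j+1}$, a quadratic term with
matrix $\sqrt\alpha\,\Gamma$, and a copy of $H^{j+1}$, all independent. By
interlacing, the eigenvalues of the compression of $W$ to $x^\perp$ are at least
$w_2,w_3,\dots$. Lemma \ref{lem:slice} with $k=1$ and \eqref{eq:jensen} now give
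\begin{equation}\label{eq:step}
\cV_j(w(a_j))\ge\mathcal E_j+\cV_{j+1}(w(a_{j+1}))
+\frac N2\log\frac{1-t_{j+1}}{1-t_j}-C\log N.
\end{equation}
The constant is uniform in $j$, since $H^j$ has the law of a Taylor remainder of
$H_N$. The errors sum to $CK\log N\le CN\alpha^2$, and
$NF_N\ge\cV_0(w(a_0))$ by \eqref{eq:jensen}. It therefore suffices to show that,
with $n=N-K$,
\begin{equation}\label{eq:two}
\sum_{j<K}\mathcal E_j\ge N\int_0^q\sqrt{\xi''}-CN\alpha^2,\qquad
\cV_K(w(a_K))\ge nF_n(\zeta)-CN\alpha^2.
\end{equation}

For the first inequality, take $\tau=C_1\alpha$ in Lemma \ref{lem:spectrum}(2)
and put $\mathcal G=(z-W)^{-1}$. Recall that $b_j^2\le C\alpha\delta_j$. For
large $C_1$ we have $b_j^2\tr\mathcal G^2\le N\delta_j/4$ and
$b_j^2\|\mathcal G\|^2\le N\delta_j/(8\log N)$. By Chernoff's bound,
$|b_j\mathcal Gg|^2\le N\delta_j$ with probability at least $1-1/N$. On this
event use the trial point $b_j\mathcal Gg+\theta e$, where $e$ is the top
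eigenvector of $W$ and $|\theta|\le2\sqrt{N\delta_j}$ is chosen to give the
correct norm. Its value is
\[
\tfrac12zN\delta_j+\tfrac12b_j^2\,g^T\mathcal Gg-\tfrac12\theta^2(z-w_1).
\]
Off this event, the maximum is at least $w_1N\delta_j/2$. By the lemma,
\[
\frac{\mathcal E_j}N\ge\delta_j\sqrt{a_j}+\frac{b_j^2}{2\sqrt{a_j}}-C\alpha^2\delta_j,
\qquad\text{while}\qquad
\int_{t_j}^{t_{j+1}}\sqrt{\xi''}\le\delta_j\sqrt{a_j}+\frac{b_{j+1}^2}{2\sqrt{a_j}}
\]
by concavity of the square root. Summing proves the first inequality in
\eqref{eq:two}, because $b_K^2\le C\alpha^2$ and
$\sum_jb_j^2(a_{j-1}^{-1/2}-a_j^{-1/2})\le C\alpha^2$.

For the second, let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of the
$N\times N$ matrix $\Gamma$, and let $\bar\lambda_i$ be the corresponding
semicircle quantiles. By \cite[Theorem 1]{LR} and \cite[Corollary 1.5]{BMP}, with
probability $1-O(N^{-2})$,
\begin{equation}\label{eq:rigid}
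\lambda_1\le2+C\alpha^2,\qquad
|\lambda_i-\bar\lambda_i|\le\frac{C\log N}{N^{2/3}\min(i,N-i)^{1/3}}
\quad\text{if }\min(i,N-i)\ge C\log N.
\end{equation}
(The corollary is stated for every cutoff of larger order than $\log N$, which
implies this form by a diagonal argument.)

The second bound in \eqref{eq:rigid} also holds for $h_i(1)$ in place of
$\lambda_i$. Indeed, $e^{-x^2/4}\mathrm{He}_N$ solves $y''+\omega^2y=0$ with
$\omega^2=N+\frac12-\frac{x^2}4$. Its Pr\"ufer angle has derivative
$\omega+O(|\omega'|/\omega)$, so the number of zeros in any interval is
$\pi^{-1}\int\operatorname{Re}\omega+O(\log N)$. In particular,
\begin{equation}\label{eq:hermite}
h_i(1)\ge2-C\big((i+\log N)/N\big)^{2/3}.
\end{equation}
Summing these bounds gives $\sum_{i\le k}(\lambda_i-h_i(1))\le Ck\alpha^2$ for
all $k\le n$. By interlacing and Lemma \ref{lem:spectrum}(1), the spectrum of an
$n\times n$ minor of $\sqrt{a_K}\,\Gamma$ is then weakly majorized by
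$w(a_K)+C\alpha^2$. A convex, symmetric, increasing function respects weak
majorization. Moreover $\cV_K$ is $N$-Lipschitz in the operator norm, which
controls both the shift and the event on which \eqref{eq:rigid} fails. Hence
$\cV_K(w(a_K))\ge\E\cV_K(\sqrt{a_K}\,\Gamma)-CN\alpha^2$, and \eqref{eq:end}
completes the proof of \eqref{eq:two}.\qed

\subsection{Proof of Lemma \ref{lem:spectrum}}

The constants in this proof do not depend on $C_0\ge1$. The flow
\eqref{eq:flow} preserves the coordinatewise order. Placing the missing
particles at $-\infty$ or at $+\infty$, we find that
$h_{i+j}\le w_i\le h_i$ after $j$ deletions. The moments
$\mathfrak m_k=\frac1N\sum h_i^k$ vanish for odd $k$ and satisfy
\[
\mathfrak m_k'=\frac k2\Big(\sum_{i+l=k-2}\mathfrak m_i\mathfrak m_l
-\frac{k-1}N\mathfrak m_{k-2}\Big).
\]
The moments of the semicircle law of variance $a$ satisfy the same equations
without the last term, so they dominate the $\mathfrak m_k$. In particular,
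$|h_i(a)|\le2\sqrt a$.

Fix $j$ and $\tau\in[\alpha,1]$, and put $y=(a_j+\tau)^{-1/2}$. For $a\le a_j$
let $\tau(a)=y^{-2}-a$ and $z(a)=1/y+ay$. Then
$z(a)-2\sqrt a=y(1/y-\sqrt a)^2$ is comparable to $\tau(a)^2$. Write
$s_k^w=\frac1N\sum_i(z(a)-w_i(a))^{-k}$, and define $s_k^h$ in the same way. For
the semicircle law the first two of these quantities are $y$ and $1/\tau(a)$.
Expanding in moments, we get
\[
s_k^w\le s_k^h,\qquad s_1^h\le y,\qquad s_2^h\le1/\tau(a).
\]
Symmetrizing \eqref{eq:flow} gives, for both configurations,
\[
s_1'=s_2(s_1-y)-s_3/N.
\]
It follows that $\tau(a)(y-s_1^h)$ vanishes at $a=0$ and has derivative at most
$C/(N\tau(a)^2)$. So $y-s_1^h\le C/(N\tau^2)$ at $a_j$.

The difference $Y=s_1^h-s_1^w$ satisfies $Y'\le s_2^wY\le Y/\tau(a)$. Hence
$\tau(a)Y$ does not increase between deletions. At each deletion it increases by
at most $C/(N\tau(a))$, and deletions are $\alpha$ apart. Therefore, at $a_j$,
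\begin{equation}\label{eq:Y}
Y\le\frac{C\log N}{N\alpha\tau}\le\frac{C\alpha^2}{C_0\tau}.
\end{equation}
This proves (2).

For (1), let $d_i=h_i-w_i\ge0$. Suppose first that $N\alpha^3\le k\le N/4$, and
take $\tau=(k/N)^{1/3}$. By \eqref{eq:hermite}, $z-h_i\le C\tau^2$ for $i\le2k$.
The $i$-th term of $NY$ is thus at least $c\tau^{-4}\min(d_i,\tau^2)$, and
\eqref{eq:Y} gives
\[
\sum_{i\le2k}\min(d_i,\tau^2)\le Ck\alpha^2/C_0.
\]
For large $C_0$ the right-hand side is less than $k\tau^2$, so $d_i<\tau^2$ for
some $i\in(k,2k]$. Then $w_k\ge2\sqrt{a_j}-C\tau^2$, and $d_i\le C\tau^2$ for all
$i\le k$. The last display now gives $\sum_{i\le k}d_i\le Ck\alpha^2$. The case
$k=\lceil N\alpha^3\rceil$ shows that $w_i\ge2\sqrt{a_j}-C\alpha^2$ for all
smaller indices, which covers $w_1$ and $k<N\alpha^3$. Finally, for $k>N/4$,
\[
\sum_{i\le k}d_i\le\sum_{i\le k}(h_i-h_{i+j})\le CK\le Ck\alpha^2.
\]
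This completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{AL} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and
fluctuations in the Sherrington--Kirkpatrick model. arXiv:2609.09103, 2026.
\bibitem{AC} A. Auffinger and W.-K. Chen. The Parisi formula has a unique
minimizer. \emph{Comm. Math. Phys.} 335, 2015.
\bibitem{BL} J. Baik and J. O. Lee. Fluctuations of the free energy of the
spherical Sherrington--Kirkpatrick model. \emph{J. Stat. Phys.} 165, 2016.
\bibitem{Bolt} E. Bolthausen. An iterative construction of solutions of the TAP
equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325,
2014.
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain. Optimal local law and central
limit theorem for $\beta$-ensembles. \emph{Comm. Math. Phys.} 390, 2022.
arXiv:2103.06841.
\bibitem{BrL} H. J. Brascamp and E. H. Lieb. On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for
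log concave functions, and with an application to the diffusion equation.
\emph{J. Funct. Anal.} 22, 1976.
\bibitem{ChenVec} H.-B. Chen. Free energy of spherical vector spin glasses.
arXiv:2611.00710, 2026.
\bibitem{CM} H.-B. Chen and J.-C. Mourrat. Free energy of non-convex
multi-species spherical spin glasses. arXiv:2609.32710, 2026.
\bibitem{ChenASS} W.-K. Chen. The Aizenman--Sims--Starr scheme and Parisi formula
for mixed $p$-spin spherical models. \emph{Electron. J. Probab.} 18, 2013.
\bibitem{ChenConv} W.-K. Chen. A Gaussian convexity for logarithmic moment
generating functions with applications in spin glasses. arXiv preprint, 2023.
\bibitem{CS} A. Crisanti and H.-J. Sommers. The spherical $p$-spin interaction
spin glass model: the statics. \emph{Z. Phys. B} 87, 1992.
\bibitem{Guerra} F. Guerra. Broken replica symmetry bounds in the mean field spin
glass model. \emph{Comm. Math. Phys.} 233, 2003.
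\bibitem{GT} F. Guerra and F. L. Toninelli. The thermodynamic limit in mean field
spin glass models. \emph{Comm. Math. Phys.} 230, 2002.
\bibitem{Ho} F.-H. Ho. Convergence of the free energy of vector spin glasses with
non-convex interactions. arXiv:2609.39307, 2026.
\bibitem{HS} B. Huang and M. Sellke. A constructive proof of the spherical Parisi
formula. arXiv:2311.15495, 2023.
\bibitem{JT} A. Jagannath and I. Tobasco. Bounds on the complexity of replica
symmetry breaking for spherical spin glasses. \emph{Proc. Amer. Math. Soc.} 146,
2018.
\bibitem{LR} M. Ledoux and B. Rider. Small deviations for beta ensembles.
\emph{Electron. J. Probab.} 15, 2010.
\bibitem{Mourrat} J.-C. Mourrat. Nonconvex interactions in mean-field spin glass
models. \emph{Probab. Math. Phys.} 2, 2021.
\bibitem{SubGibbs} E. Subag. The geometry of the Gibbs measure of pure spherical
spin glasses. \emph{Invent. Math.} 210, 2017.
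\bibitem{SubFollow} E. Subag. Following the ground states of full-RSB spherical
spin glasses. \emph{Comm. Pure Appl. Math.} 74, 2021.
\bibitem{SubConv} E. Subag. Convergence of the free energy for spherical spin
glasses. arXiv preprint, March 2022.
\bibitem{Tal} M. Talagrand. Free energy of the spherical mean field model.
\emph{Probab. Theory Related Fields} 134, 2006.
\bibitem{TalLD} M. Talagrand. Large deviations, Guerra's and A.S.S. schemes, and
the Parisi hypothesis. \emph{J. Stat. Phys.} 126, 2007.
\bibitem{Convex} \emph{The convex structure of the Crisanti--Sommers formula for
multi-species spin glasses.} arXiv:2612.07384, 2026.
\end{thebibliography}
\end{document}
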